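\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red,urlcolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{Absolutely continuous spectrum on Coxeter groups via trace class commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Cayley graph of a Coxeter group has purely absolutely
continuous spectrum whenever every finite standard parabolic subgroup contains
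fewer than half of the generators. The spectral density satisfies an explicit
bound, which persists under small invariant perturbations of arbitrary range.
For irreducible right-angled groups of rank at least five, the density is
bounded for all positive edge weights, without any condition on the finite
subgroups. Every infinite right-angled Coxeter group has purely absolutely
continuous spectrum.
\end{abstract}

\section{Introduction}\label{introduction}

Let $(W,S)$ be a Coxeter system of finite rank $n=|S|\ge1$, with identity $e$
and length function $\ell$. A set $T\subset S$ is called \emph{spherical} if
the subgroup $W_T$ that it generates is finite. We write $d$ for the largest
cardinality of a spherical set. On $\ell^2(W)$, consider the bounded
self-adjoint operator
\begin{equation}\label{operator}
(Hf)(g)=\sum_{s\in S}c_s f(gs)+\sum_{w\in W}b_w f(gw),\qquad g\in W,
\end{equation}
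where $c_s>0$, $b_{w^{-1}}=\overline{b_w}$, and
\[
\|b\|_\ell:=\sum_{w\in W}\ell(w)\,|b_w|<\infty .
\]
For $c_s=1$ and $b=0$, this is the adjacency operator of the Cayley graph of
$(W,S)$. The spectral measure of $H$, or density of states, is
\[
\mu(I)=\langle \mathbf 1_I(H)\delta_e,\delta_e\rangle .
\]
Since $H$ commutes with left translations, every vector $\delta_g$ has the same
spectral measure. Hence $H$ has purely absolutely continuous spectrum if and
only if $\mu$ has a density. Our goal is to bound $\mu(I)$ by a multiple of the
length $|I|$ of the interval $I$.

The study of such measures goes back to Kesten \cite{Kesten}; a recent survey
is \cite{BordenaveSurvey}. On an infinite group they can be purely atomic, as
Grigorchuk and \.{Z}uk \cite{GZ} showed for the lamplighter group. Most known
proofs of absolute continuity rest on an exact description of the resolvent.
Fourier analysis gives one for virtually abelian groups. On virtually free
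groups and periodic trees the Green function is algebraic \cite{ABS,Woess}.
For free products, subordination led Belinschi \cite{Bel08,Bel14} to the
Lebesgue decomposition and to a criterion for a bounded density.

Much less is known without such a description. Bordenave, Sen and Vir\'ag
\cite{BSV} gave combinatorial criteria that exclude atoms, and Bordenave
\cite{BordenaveLog} strengthened conclusions of this type to
$\mu(I)=O(1/\log(1/|I|))$. Nachmias \cite{Nachmias} proved that regular
hyperbolic tilings have no $\ell^2$ eigenfunctions, and observed that the
logarithmic bound holds for them as well. Becker and Oltman \cite{BO} found
absolutely continuous spectrum for the weakly disordered Anderson model on the
Cayley graph of the right-angled pentagon group. For right-angled $W$ and
$b=0$, the measure $\mu$ is a graph convolution of two-point laws.
Charlesworth and Jekel \cite{CJ} point out that no tractable method for
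computing graph convolutions is known in general, and they ask for their atoms.
Absolute continuity on an infinite Cayley graph also appears as a hypothesis in
the quantum mixing theorems of Bordenave, Letrouit and Sabri \cite{BLS}.

Among the irreducible, non-affine, one-ended Coxeter groups, we know of none
for which the adjacency operator is proved in the literature to be purely
absolutely continuous. We therefore consider the following problem.

\medskip\noindent\textbf{Main question.} \emph{When is the spectral measure of
an infinite Coxeter group absolutely continuous, and when is its density
bounded?}\medskip

To state our answer, put $c(T)=\sum_{s\in T}c_s$ and
\[
\gamma=\max\{c(T):T\text{ is spherical}\},\qquad \kappa=c(S)-2\gamma .
\]
Thus $\kappa>0$ means that each spherical set carries less than half of the
total weight.

\begin{theorem}[Main Result]\label{main}
The operator \eqref{operator} has the following properties.\newline
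(i) If $\|b\|_\ell<\kappa$, then $H$ has purely absolutely continuous spectrum
and
\[
\frac{d\mu}{dt}\le\frac{n}{2(\kappa-\|b\|_\ell)} .
\]
In particular, if $n>2d$, then the adjacency operator has a spectral density
bounded by $n/(2n-4d)$.\newline
(ii) If $\|b\|_\ell=\kappa$, then $\mu(I)^2\le n|I|/(4\gamma)$ for every
bounded interval $I$. In particular, if $n=2d$, then the adjacency operator has
no eigenvalues.\newline
(iii) Let $W$ be right-angled and irreducible, with $n\ge5$. For every choice
of the weights $c_s>0$ there is $\kappa_0>0$ such that the first assertion of
(i) holds with $\kappa_0$ in place of $\kappa$.\newline
(iv) If $W$ is right-angled and infinite and $b=0$, then $H$ has purely
absolutely continuous spectrum.
\end{theorem}

\begin{remark}
The condition $n>2d$ involves neither planarity nor hyperbolicity. It holds in
the following cases.
\begin{itemize}
\item $W$ is the reflection group of a Coxeter polytope in $\mathbb H^k$ with
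more than $2k$ facets, since then $d\le k$. For the right-angled dodecahedron,
the density is at most $1$.
\item $n\ge5$ and no two generators commute, since then $d\le2$.
\item With probability tending to one as $n\to\infty$, the labels $m_{st}$ are
chosen independently from a fixed law that is not concentrated at $2$. Indeed,
the diagram of a finite Coxeter group is a forest, so at least $d/2$ generators
commute pairwise. With high probability this forces $d=O(\log n)$.
\end{itemize}
Part (i) also holds with matrix coefficients; see Appendix \ref{matrix}.
\end{remark}

\begin{remark}
The infinite dihedral group has $n=2d$, and its adjacency operator has the
arcsine law. So $n\ge2d$ does not suffice for a bounded density, and the
H\"older exponent $1/2$ in (ii) is optimal. The arcsine law also arises on
$\mathbb Z_2*\mathbb Z_2*\mathbb Z_2$ with unit weights and $b=-\delta_s$,
where $\|b\|_\ell=\kappa=1$. So the range of perturbations in (i) cannot be
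enlarged in general. Appendix \ref{rank four} shows that (iii) fails in rank
four.
\end{remark}

\begin{remark}
Theorem \ref{main} does not answer the main question for every Coxeter group.
For example, it does not cover the adjacency operators of the compact
hyperbolic simplex groups, for which $d=n-1$.
\end{remark}

We now outline the argument. Each root $\alpha$ determines a wall, which cuts
the Cayley graph into two halves. Let $R_\alpha$ be the unitary operator that
reflects a function in this wall and changes its sign on one half. When $b=0$,
the commutator $[R_\alpha,H]$ is a multiplication operator. It is supported on
the vertices next to the wall, and it is positive on one side and negative on
the other. It usually has infinite rank, but its rank is finite relative to the
stabilizer of $\alpha$. Therefore its compression to the spectral subspace of
an interval $I$ has relative trace norm $O(|I|)$.

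It follows that $\psi=\mathbf 1_I(H)\delta_e$ puts the same mass on the two
sides of every wall, up to an error whose sum over all walls is $O(|I|)$. If
$\kappa>0$, most of the edge weight at each vertex points away from $e$. Such a
balance is then possible only if $\|\psi\|^2=\mu(I)$ is itself $O(|I|)$. For
right-angled groups, the balance forces $\psi$ to concentrate on a thin set of
words, and this contradicts the approximate eigenvalue equation.

The use of positive commutators goes back to Putnam \cite{Putnam} and Kato
\cite{Kato}, and it was applied to adjacency operators in \cite{MRT}. Finite
rank commutators were used by Charlesworth and Shlyakhtenko \cite{CS} to study
the regularity of spectral measures in free probability. Counting walls by the
length function is the device of \cite{BJS}, and reflections in walls were
applied to random walks by Lyons and White \cite{LW}.

The rest of the paper is arranged as follows. Section \ref{framework} fixes
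notation and states four auxiliary theorems. In Section \ref{proof of main} we
deduce Theorem \ref{main} from them. Section \ref{trace section} proves the two
that hold for all Coxeter groups, and Section \ref{right-angled section} proves
the two that concern right-angled groups. The appendix contains the example of
rank four and the extension to matrix coefficients. Figure \ref{roadmap} shows
how the results depend on each other.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[every node/.style={align=center,font=\footnotesize}]
\node (m) at (0,0) {\textbf{Theorem \ref{main}}};
\node (a) at (-3.6,-1.2) {\textbf{Parts (i)--(ii)}};
\node (b) at (2.4,-1.2) {\textbf{Parts (iii)--(iv)}};
\node (c) at (-3.6,-2.6) {\textbf{Balance across walls}\\Thm.~\ref{balance}};
\node (d) at (0.7,-2.6) {\textbf{Concentration}\\Thm.~\ref{concentration}};
\node (e) at (4.1,-2.6) {\textbf{Unique neighbours}\\Thm.~\ref{unique}};
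\node (f) at (-3.6,-4) {\textbf{Trace estimate}\\Thm.~\ref{trace estimate}};
\draw (m)--(a); \draw (m)--(b); \draw (a)--(c); \draw (b)--(d);
\draw (b)--(e); \draw (c)--(d); \draw (c)--(f);
\end{tikzpicture}
\caption{Structure of the proof.}\label{roadmap}
\end{figure}

\section{Operator-theoretic and combinatorial framework}\label{framework}

\subsection{Roots and descents}

Let $\Phi=\{w\alpha_s:w\in W,\ s\in S\}$ be the root system of the geometric
representation of $W$, with simple roots $\alpha_s$. Each root $\beta$ is
either positive or negative, and we write $\sgn\beta=\pm1$ accordingly. The
descent set of $g\in W$ is
\[
\Des(g)=\{s\in S:\ell(gs)<\ell(g)\}.
\]
We use the following standard facts; see \cite[Chapter 5]{Humphreys} and
\cite[Chapter 4]{Davis}.

\begin{lemma}\label{Coxeter facts}
(i) For every $g\in W$, the set $\Des(g)$ is spherical, and $s\in\Des(g)$ if
and only if $\sgn(g\alpha_s)=-1$.\newline
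(ii) For every $w\in W$, exactly $\ell(w)$ positive roots $\beta$ have $w\beta$
negative.\newline
(iii) The reflection $r_\alpha=wsw^{-1}$ depends only on the root
$\alpha=w\alpha_s$. It satisfies $r_\alpha\alpha=-\alpha$ and
$gr_\alpha g^{-1}=r_{g\alpha}$ for all $g\in W$.\newline
(iv) For $T\subset S$, each coset $gW_T$ has a unique shortest element $g_0$,
and $\ell(g_0v)=\ell(g_0)+\ell(v)$ for all $v\in W_T$.
\end{lemma}

Fix a set $\mathcal O$ of representatives of the $W$-orbits in $\Phi$. Each
orbit is stable under $\beta\mapsto-\beta$. For $\alpha\in\mathcal O$, let
$n_\alpha$ be the number of simple roots in $W\alpha$, and let
$\ell_\alpha(w)$ be the number of positive roots $\beta\in W\alpha$ with
$w\beta$ negative. Then
\begin{equation}\label{orbit sums}
\sum_{\alpha\in\mathcal O}n_\alpha=n,\qquad
\sum_{\alpha\in\mathcal O}\ell_\alpha(w)=\ell(w).
\end{equation}

\subsection{The trace attached to a wall}

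The left and right regular representations are
\[
\lambda(h)\delta_g=\delta_{hg},\qquad \rho(w)\delta_g=\delta_{gw^{-1}}.
\]
In this notation,
\[
H=A+\sum_{w\in W}b_w\rho(w),\qquad A:=\sum_{s\in S}c_s\rho(s).
\]

For $\alpha\in\mathcal O$, let $Z_\alpha=\{h\in W:h\alpha=\alpha\}$, and let
$\mathcal N_\alpha$ be the commutant of $\lambda(Z_\alpha)$ in $B(\ell^2(W))$.
The map $Z_\alpha g\mapsto g^{-1}\alpha$ is a bijection from the right cosets
of $Z_\alpha$ onto $W\alpha$. For each $\beta\in W\alpha$, choose $g_\beta$
with $g_\beta^{-1}\alpha=\beta$. This identifies $\ell^2(W)$ with
$\ell^2(Z_\alpha)\otimes\ell^2(W\alpha)$, and $\mathcal N_\alpha$ with the
tensor product of the right group von Neumann algebra of $Z_\alpha$ and
$B(\ell^2(W\alpha))$. Hence
\[
\Tr_\alpha(X)=\sum_{\beta\in W\alpha}
\langle X\delta_{g_\beta},\delta_{g_\beta}\rangle
\]
is a faithful normal semifinite trace on $\mathcal N_\alpha$. We write
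$\|X\|_{1,\alpha}=\Tr_\alpha|X|$ and
$\|X\|_{2,\alpha}^2=\Tr_\alpha(X^*X)$. These norms are invariant under
adjoints, and
\[
|\Tr_\alpha X|\le\|X\|_{1,\alpha},\quad
\|XY\|_{1,\alpha}\le\|X\|\,\|Y\|_{1,\alpha},\quad
\|XY\|_{1,\alpha}\le\|X\|_{2,\alpha}\|Y\|_{2,\alpha}.
\]

Define $\chi:\Phi\to\mathbb R$ by $\chi(\pm\alpha_s)=\pm c_s$ for $s\in S$,
and $\chi=0$ on all other roots. Let $D_\alpha\in\mathcal N_\alpha$ be the
multiplication operator
\[
D_\alpha\delta_g=\chi(g^{-1}\alpha)\,\delta_g .
\]

From now on, $I$ is a bounded interval, possibly a single point, and
\[
P=\mathbf 1_I(H),\qquad \psi=P\delta_e .
\]
The projection $P$ commutes with $\lambda(W)$. Therefore it lies in every
$\mathcal N_\alpha$, and
\begin{equation}\label{psi facts}
P\delta_g=\lambda(g)\psi,\qquad \|\psi\|^2=\psi(e)=\mu(I),\qquad
\psi(g^{-1})=\overline{\psi(g)} .
\end{equation}

\begin{theorem}[Proof deferred to Section \ref{trace proof}]
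\label{trace estimate}
For every bounded interval $I$,
\[
\sum_{\alpha\in\mathcal O}\|PD_\alpha P\|_{1,\alpha}
\le n|I|+2\|b\|_\ell\,\mu(I).
\]
\end{theorem}

Pairing this estimate with multiplication operators gives the inequality on
which all four parts of Theorem \ref{main} depend.

\begin{theorem}[Proof deferred to Section \ref{balance proof}]\label{balance}
Let $y:\Phi\to[-1,1]$ satisfy $y(-\beta)=-y(\beta)$. Then
\[
\Bigl|\sum_{g\in W}|\psi(g)|^2\sum_{s\in S}c_s\,y(g\alpha_s)\Bigr|
\le\frac n2|I|+\|b\|_\ell\,\mu(I).
\]
\end{theorem}

\subsection{Regular elements of right-angled groups}\label{regular}

In this subsection $W$ is right-angled, that is, $m_{su}\in\{2,\infty\}$ for
all $s\ne u$. Its diagram $\mathcal D$ is the graph on $S$ whose edges are the
non-commuting pairs. The group is irreducible if $\mathcal D$ is connected. A
set is spherical if and only if it contains no edge of $\mathcal D$.

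By Tits' solution of the word problem \cite[Section 3.4]{Davis}, two reduced
words for the same element differ by a sequence of interchanges of adjacent
commuting letters. Let $\{s,u\}$ be an edge of $\mathcal D$. If we delete all
letters other than $s$ and $u$ from a reduced word for $g$, the resulting
string therefore depends only on $g$. We denote it by $\pi_{su}(g)$. No
cancellations are performed in this string.

\begin{definition}
An element $g\in W$ is \emph{regular} if, for every edge $\{s,u\}$ of
$\mathcal D$, one of $s$ and $u$ belongs to $\Des(g)$ and the string
$\pi_{su}(g)$ ends in $su$ or $us$. The set of regular elements is denoted by
$\mathcal R$.
\end{definition}

The descent set of a regular element contains exactly one end of each edge.
So $\mathcal R$ is empty unless $\mathcal D$ is bipartite. If $\mathcal D$ is
connected and bipartite, with sides $T_1$ and $T_2$, then
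\[
\mathcal R=\mathcal R_1\sqcup\mathcal R_2,\qquad
\mathcal R_i=\{g\in\mathcal R:\Des(g)=T_i\}.
\]

Let $c_*=\min_s c_s$. When $\mu(I)>0$, we define a probability measure $\nu$ on
$W$ and a number $\varepsilon\ge0$ by
\begin{equation}\label{epsilon}
\nu(\{g\})=\frac{|\psi(g)|^2}{\mu(I)},\qquad
\varepsilon=\frac1{c_*}\Bigl(\frac{n|I|}{2\mu(I)}+\|b\|_\ell\Bigr).
\end{equation}
We also put $E_s=\{g\in W:s\in\Des(g)\}$.

\begin{theorem}[Proof deferred to Section \ref{concentration proof}]
\label{concentration}
Let $W$ be right-angled and $\mu(I)>0$. Then:\newline
(i) $|\nu(E_s)-\frac12|\le\varepsilon/2$ for every $s\in S$;\newline
(ii) $\nu(W\setminus(E_s\cup E_u))\le\varepsilon$ for every edge $\{s,u\}$ of
$\mathcal D$;\newline
(iii) $\nu(W\setminus\mathcal R)\le3n^2\varepsilon$.
\end{theorem}

The last auxiliary theorem shows that $\mathcal R$ is too thin to carry an
approximate eigenfunction.

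\begin{theorem}[Proof deferred to Section \ref{unique proof}]\label{unique}
Let $W$ be right-angled, and let $\mathcal D$ be connected and bipartite with
$|T_1|\ge3$. Let $g\in\mathcal R_1$ and $s\in T_1$. Then $gs\notin\mathcal R$,
and $gsu\notin\mathcal R$ for every $u\in S\setminus\{s\}$.
\end{theorem}

\section{Proof of Theorem \ref{main}}\label{proof of main}

\subsection{Proof of Theorem \ref{main}(i) and (ii)}

Apply Theorem \ref{balance} with $y=\sgn$. By Lemma \ref{Coxeter facts}(i),
\[
\sum_{s\in S}c_s\sgn(g\alpha_s)=c(S)-2c(\Des(g))\ge\kappa,\qquad g\in W.
\]
At $g=e$ the left side equals $c(S)=\kappa+2\gamma$. Using \eqref{psi facts},
we obtain
\begin{equation}\label{master}
(\kappa-\|b\|_\ell)\,\mu(I)+2\gamma\,\mu(I)^2\le\frac n2|I|
\end{equation}
for every bounded interval $I$.

If $\|b\|_\ell<\kappa$, then \eqref{master} shows that $\mu$ is at most
$n/(2(\kappa-\|b\|_\ell))$ times Lebesgue measure. This proves (i). If
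$\|b\|_\ell=\kappa$, then \eqref{master} is the inequality in (ii). The
statements about the adjacency operator follow because $\kappa=n-2d$ for unit
weights.

\begin{remark}
Let $\theta_s\in[0,1]$ take equal values on conjugate generators. Then
$y(g\alpha_s)=\theta_s\sgn(g\alpha_s)$ is a well-defined odd function on
$\Phi$. With this choice, the same argument proves (i) with $\kappa$ computed
from the weights $\theta_sc_s$ instead of $c_s$.
\end{remark}

\subsection{Proof of Theorem \ref{main}(iii)}\label{part three}

Call a connected diagram \emph{exceptional} if it is bipartite and both sides
have at most two vertices. An exceptional diagram has $n\le4$. We prove the
conclusion of (iii) for every connected diagram that is not exceptional.

The coefficient $b_e$ only translates $\mu$, so we may assume that $b_e=0$.
Then $\|H-A\|\le\|b\|_\ell$. We claim that there is $\varepsilon_0>0$,
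depending only on $n$ and the weights $c_s$, such that
\begin{equation}\label{claim}
\varepsilon\ge\varepsilon_0\qquad\text{whenever }\mu(I)>0 .
\end{equation}
By \eqref{epsilon}, this gives $(\kappa_0-\|b\|_\ell)\mu(I)\le n|I|/2$ with
$\kappa_0=c_*\varepsilon_0$, as required.

If $\mathcal D$ is not bipartite, then $\mathcal R$ is empty. Theorem
\ref{concentration}(iii) then gives \eqref{claim} with
$\varepsilon_0=1/(3n^2)$.

Suppose now that $\mathcal D$ is bipartite, and label the sides so that
$|T_1|\ge3$. Fix $s\in T_1$ and a point $t\in I$ in the spectrum of $H$. Put
$\varphi=\mathbf 1_{\mathcal R}\psi$. For $g\in\mathcal R_1$, Theorem
\ref{unique} gives
\[
((A-t)\varphi)(gs)=\sum_{u\in S}c_u\varphi(gsu)-t\varphi(gs)=c_s\psi(g).
\]
Summing the squared moduli over $g\in\mathcal R_1$, we find
\begin{equation}\label{lower}
c_*\,\nu(\mathcal R_1)^{1/2}\|\psi\|\le\|(A-t)\varphi\|
\le\|(A-t)\psi\|+\|A-t\|\,\|\psi-\varphi\| .
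\end{equation}
Since $n\ge2$ and $\mu(I)\le1$, the definition of $\varepsilon$ yields
\[
\|(A-t)\psi\|\le(|I|+\|b\|_\ell)\|\psi\|\le c_*\varepsilon\|\psi\|,
\qquad \|A-t\|\le2c(S)+c_*\varepsilon .
\]
Moreover, $\mathcal R_1=\mathcal R\cap E_s$. So Theorem \ref{concentration}
gives
\[
\nu(\mathcal R_1)\ge\frac12-\frac\varepsilon2-3n^2\varepsilon,\qquad
\|\psi-\varphi\|^2\le3n^2\varepsilon\|\psi\|^2 .
\]
Substituting these four bounds into \eqref{lower}, we arrive at
\[
\frac12-\frac\varepsilon2-3n^2\varepsilon
\le\Bigl(\varepsilon+\Bigl(\frac{2c(S)}{c_*}+\varepsilon\Bigr)
n\sqrt{3\varepsilon}\Bigr)^2 .
\]
This inequality fails for all sufficiently small $\varepsilon\ge0$. Thus
\eqref{claim} holds, and (iii) is proved.

\subsection{Proof of Theorem \ref{main}(iv)}

If $W=W_1\times W_2$ is a decomposition into standard parabolic subgroups, then
$A=A_1\otimes1+1\otimes A_2$, and $\mu$ is the convolution of the two spectral
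measures. A convolution is absolutely continuous as soon as one factor is. We
may therefore assume that $W$ is infinite and irreducible. By Section
\ref{part three}, only the exceptional diagrams with $n\ge2$ remain. These are
the paths with two, three or four vertices, and the cycle of length four.

We first exclude atoms. Suppose that $I=\{t\}$ and $\mu(I)>0$. Then
$\varepsilon=0$. The identity has no descents, so Theorem
\ref{concentration}(ii) gives $\nu(\{e\})=0$. However,
$\nu(\{e\})=\mu(I)>0$ by \eqref{psi facts}, a contradiction.

In each of the four cases, the graph of commuting pairs of generators is a
forest. Hence $W$ is the fundamental group of a finite tree of finite groups,
and so it is virtually free. Woess \cite{Woess} proved that the Green function
of a finitely supported random walk on a finitely generated virtually free
group is algebraic. Applied to the step distribution $c_s/c(S)$, this shows
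that
\[
G_\mu(z)=\int\frac{d\mu(t)}{z-t}
\]
satisfies a nontrivial polynomial equation with coefficients in $\mathbb C[z]$.
Thus $G_\mu$ is bounded near every real point at which the leading coefficient
does not vanish. By Stieltjes inversion, $\mu$ is absolutely continuous outside
a finite set. Since $\mu$ has no atoms, it is absolutely continuous. This
finishes the proof of Theorem \ref{main}.

\section{Proof of the trace estimate and the balance inequality}
\label{trace section}

\subsection{The commutator with a signed reflection}

Fix $\alpha\in\mathcal O$. Define a unitary operator $R_\alpha$ by
\[
R_\alpha\delta_g=-\sgn(g^{-1}\alpha)\,\delta_{r_\alpha g}.
\]
The elements of $Z_\alpha$ fix $\alpha$ and commute with $r_\alpha$, so
$R_\alpha\in\mathcal N_\alpha$. For $w\in W$, set
\[
J_w=\tfrac12[R_\alpha,\rho(w)]\in\mathcal N_\alpha .
\]

\begin{lemma}\label{commutator}
Let $g\in W$ and $\beta=g^{-1}\alpha$. Then
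\begin{equation}\label{Jw}
J_w\delta_g=\frac{\sgn\beta-\sgn(w\beta)}2\;\delta_{gr_\beta w^{-1}} .
\end{equation}
Consequently,
\begin{equation}\label{commutator identity}
\tfrac12[R_\alpha,H]=D_\alpha+\sum_{w\in W}b_wJ_w ,
\end{equation}
where the series converges in operator norm.
\end{lemma}

\begin{proof}
We have
\[
R_\alpha\rho(w)\delta_g=-\sgn(w\beta)\,\delta_{r_\alpha gw^{-1}},\qquad
\rho(w)R_\alpha\delta_g=-\sgn(\beta)\,\delta_{r_\alpha gw^{-1}} .
\]
By Lemma \ref{Coxeter facts}(iii), $r_\alpha g=gr_\beta$, and \eqref{Jw}
follows.

Now let $w=s\in S$. By Lemma \ref{Coxeter facts}(ii), $s$ changes the sign of
the roots $\pm\alpha_s$ and of no others. For these two roots, $r_\beta=s$.
Hence $J_s\delta_g=\pm\delta_g$ if $\beta=\pm\alpha_s$, and $J_s\delta_g=0$
otherwise. This shows that $\sum_sc_sJ_s=D_\alpha$. Since
$\sum_w|b_w|<\infty$, we obtain \eqref{commutator identity}.
\end{proof}

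The next lemma controls the perturbation.

\begin{lemma}\label{perturbation}
For every $w\in W$, we have
$\|PJ_wP\|_{1,\alpha}\le2\ell_\alpha(w)\,\mu(I)$.
\end{lemma}

\begin{proof}
The set $\Lambda=\{\beta\in W\alpha:\sgn(w\beta)\ne\sgn\beta\}$ has
$2\ell_\alpha(w)$ elements. Let $F_w\in\mathcal N_\alpha$ be multiplication by
the indicator function of $\{g:g^{-1}\alpha\in\Lambda\}$. By \eqref{Jw},
$J_w=J_wF_w$. Both $J_w$ and $F_w$ send $\delta_{g_\beta}$ to a vector of the
form $\pm\delta_h$ if $\beta\in\Lambda$, and to zero otherwise. Since
$\|P\delta_h\|^2=\mu(I)$ for every $h\in W$,
\[
\|PJ_w\|_{2,\alpha}^2=\|PF_w\|_{2,\alpha}^2=2\ell_\alpha(w)\,\mu(I).
\]
The lemma now follows from
$\|PJ_wP\|_{1,\alpha}\le\|PJ_w\|_{2,\alpha}\|F_wP\|_{2,\alpha}$.
\end{proof}

\subsection{Proof of Theorem \ref{trace estimate}}\label{trace proof}

Let $t$ be the midpoint of $I$, so that $\|(H-t)P\|\le|I|/2$. From
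\[
P[R_\alpha,H]P=PR_\alpha(H-t)P-P(H-t)R_\alpha P
\]
we get
\begin{equation}\label{norm bound}
\bigl\|\tfrac12P[R_\alpha,H]P\bigr\|\le|I|/2 .
\end{equation}

Let $F$ be the support projection of $D_\alpha$. Then
$\Tr_\alpha F=2n_\alpha$. Let $Q\in\mathcal N_\alpha$ be the projection onto
the closure of the range of $PF$. By the polar decomposition of $PF$, the
projection $Q$ is equivalent in $\mathcal N_\alpha$ to a subprojection of $F$.
Hence $\Tr_\alpha Q\le2n_\alpha$. We also have $PD_\alpha P=QPD_\alpha P$. So
\eqref{commutator identity} gives
\[
PD_\alpha P=\tfrac12\,QP[R_\alpha,H]P-\sum_{w\in W}b_w\,QPJ_wP .
\]
By Lemma \ref{perturbation}, the series converges in the norm
$\|\cdot\|_{1,\alpha}$ as well. Using \eqref{norm bound} for the first term,
we conclude that
\[
\|PD_\alpha P\|_{1,\alpha}
\le n_\alpha|I|+2\mu(I)\sum_{w\in W}\ell_\alpha(w)|b_w| .
\]
It remains to sum over $\alpha\in\mathcal O$ and apply \eqref{orbit sums}.

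\subsection{Proof of Theorem \ref{balance}}\label{balance proof}

For $\beta\in\Phi$, let $Y_\beta$ be multiplication by the function
$g\mapsto y(g^{-1}\beta)$. Then
\[
\|Y_\beta\|\le1,\qquad Y_{-\beta}=-Y_\beta,\qquad
\lambda(h)^*Y_\beta\lambda(h)=Y_{h^{-1}\beta}.
\]
In particular, $Y_\alpha\in\mathcal N_\alpha$ for $\alpha\in\mathcal O$. Since
$D_\alpha$ has finite trace norm, the trace property and \eqref{psi facts} give
\begin{align*}
\Tr_\alpha(Y_\alpha PD_\alpha P)
&=\Tr_\alpha(PY_\alpha PD_\alpha)
=\sum_{\beta\in W\alpha}\chi(\beta)
\langle Y_\alpha\lambda(g_\beta)\psi,\lambda(g_\beta)\psi\rangle\\
&=\sum_{\beta\in W\alpha}\chi(\beta)\langle Y_\beta\psi,\psi\rangle
=2\sum_{s:\,\alpha_s\in W\alpha}c_s\langle Y_{\alpha_s}\psi,\psi\rangle .
\end{align*}
The left side has modulus at most $\|PD_\alpha P\|_{1,\alpha}$. Summing over
$\alpha\in\mathcal O$ and applying Theorem \ref{trace estimate}, we get
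\[
\Bigl|\sum_{g\in W}|\psi(g)|^2\sum_{s\in S}c_s\,y(g^{-1}\alpha_s)\Bigr|
\le\frac n2|I|+\|b\|_\ell\,\mu(I).
\]
Since $|\psi(g^{-1})|=|\psi(g)|$, we may replace $g^{-1}$ by $g$. This proves
Theorem \ref{balance}.

\section{Proof of the properties of regular elements}
\label{right-angled section}

Throughout this section $W$ is right-angled. For $s\in S$, let $\st(s)$ be the
set of generators that commute with $s$, including $s$ itself.

\subsection{Proof of Theorem \ref{concentration}}\label{concentration proof}

We begin by specializing Theorem \ref{balance} to the walls of a single
generator.

\begin{lemma}\label{single}
Let $s\in S$, and let $B\subset W$ be a union of cosets $gW_{\st(s)}$. Then
\[
|\nu(B\cap E_s)-\nu(B\setminus E_s)|\le\varepsilon .
\]
\end{lemma}

\begin{proof}
We first recall why the centralizer of $s$ is $W_{\st(s)}$. Let $h$ commute
with $s$. Replacing $h$ by $hs$ if necessary, we may assume that
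$\ell(sh)=\ell(hs)=\ell(h)+1$. For $u\notin\st(s)$, the strings
$s\,\pi_{su}(h)$ and $\pi_{su}(h)\,s$ then coincide. This is possible only if
$u$ does not occur in $\pi_{su}(h)$. Hence $h\in W_{\st(s)}$.

If $g\alpha_s=\pm g'\alpha_s$, then $g^{-1}g'$ commutes with $s$, and so
$\mathbf 1_B(g)=\mathbf 1_B(g')$. Therefore
\[
y(g\alpha_s)=\mathbf 1_B(g)\sgn(g\alpha_s)
\]
defines an odd function on $W\alpha_s$. Extend it by zero to $\Phi$. Distinct
generators have distinct images in the abelianization $\mathbb Z_2^S$, so they
are not conjugate. Thus $y(g\alpha_u)=0$ for all $g\in W$ and $u\ne s$. By
Theorem \ref{balance},
\[
c_s\,|\nu(B\setminus E_s)-\nu(B\cap E_s)|\le c_*\varepsilon,
\]
and $c_s\ge c_*$.
\end{proof}

\textit{\textbf{Proof of Theorem \ref{concentration}:}} Part (i) is Lemma
\ref{single} with $B=W$. If $\{s,u\}$ is an edge of $\mathcal D$, then $E_s$
and $E_u$ are disjoint, because descent sets are spherical. So (ii) follows
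from (i).

For (iii), fix an edge $\{s,u\}$. Given $g\in W$, let $g_0$ be the shortest
element of $gW_{\st(s)}$, and set
\[
B=\{g\in W:\pi_{su}(g_0)\text{ ends in }u\}.
\]
This is a union of cosets of $W_{\st(s)}$. We have
$W_{\st(s)}=W_{\st(s)\setminus\{s\}}\times\langle s\rangle$ and
$u\notin\st(s)$. Hence Lemma \ref{Coxeter facts}(iv) gives
\[
\pi_{su}(g)=\pi_{su}(g_0)\,s\quad\text{if }g\in E_s,\qquad
\pi_{su}(g)=\pi_{su}(g_0)\quad\text{if }g\notin E_s .
\]
It follows that $E_u\subset B\setminus E_s$, and that $\pi_{su}(g)$ ends in
$us$ for every $g\in B\cap E_s$. By Lemma \ref{single} and part (i),
\[
\nu(E_s\setminus B)=\nu(E_s)-\nu(B\cap E_s)
\le\nu(E_s)-\nu(E_u)+\varepsilon\le2\varepsilon .
\]
So the elements $g\in E_s$ for which $\pi_{su}(g)$ does not end in $us$ have
total mass at most $2\varepsilon$. The same holds with $s$ and $u$
interchanged. Together with (ii), this shows that the condition defining
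regularity fails at the edge $\{s,u\}$ on a set of mass at most $5\varepsilon$.
There are fewer than $n^2/2$ edges, and (iii) follows.

\subsection{Proof of Theorem \ref{unique}}\label{unique proof}

If $u$ and $v$ are distinct commuting generators, then $u\alpha_v=\alpha_v$. By
Lemma \ref{Coxeter facts}(i), for every $x\in W$,
\begin{equation}\label{descent rule}
v\in\Des(xu)\iff v\in\Des(x),\qquad u\in\Des(xu)\iff u\notin\Des(x).
\end{equation}
The elements of $T_1$ commute pairwise, and so do those of $T_2$.

Put $h=gs$. By \eqref{descent rule},
\[
\Des(h)\cap T_1=T_1\setminus\{s\},\qquad
\Des(hu)\cap T_1=T_1\setminus\{s,u\}\quad(u\in T_1\setminus\{s\}).
\]
Since $|T_1|\ge3$, these are nonempty proper subsets of $T_1$. So neither $h$
nor any of these elements $hu$ is regular.

It remains to treat $u\in T_2$. Suppose that $g'=hu$ is regular. There are two
cases.

\medskip\noindent\emph{Case 1: $\Des(g')=T_2$.} Here
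$\ell(g)=\ell(g')=\ell(h)+1$. If $\{s,u\}$ is an edge of $\mathcal D$, then
\[
\pi_{su}(g)=\pi_{su}(h)\,s,\qquad \pi_{su}(g')=\pi_{su}(h)\,u .
\]
The regularity of $g$ forces $\pi_{su}(h)$ to end in $u$, and that of $g'$
forces it to end in $s$. This is impossible, so $\{s,u\}$ is not an edge.

By \eqref{descent rule}, the spherical set $\Des(h)$ contains both
$T_1\setminus\{s\}$ and $T_2\setminus\{u\}$. So there is no edge between these
two sets either. Consequently, no edge joins $\{s\}\cup(T_2\setminus\{u\})$ to
its complement $\{u\}\cup(T_1\setminus\{s\})$. This contradicts the
connectedness of $\mathcal D$.

\medskip\noindent\emph{Case 2: $\Des(g')=T_1$.} Here $u\in\Des(h)$, and
$g=g'us$ with $\ell(g)=\ell(g')+2$. The spherical set $\Des(h)$ contains $u$
and $T_1\setminus\{s\}$, so $s$ is the only neighbour of $u$ in $\mathcal D$.
Since $\mathcal D$ is connected and has more than two vertices, $s$ has a
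neighbour $v\ne u$. Then
\[
\pi_{sv}(g)=\pi_{sv}(g')\,s .
\]
As $s\in\Des(g')$, the string $\pi_{sv}(g')$ ends in $s$. Hence $\pi_{sv}(g)$
ends in $ss$, which contradicts the regularity of $g$.

\medskip Both cases are impossible, and Theorem \ref{unique} is proved.

\appendix
\section{Appendix}

\subsection{An unbounded density in rank four}\label{rank four}

Let $W=\mathbb Z_2^2*\mathbb Z_2^2$, with unit weights and $b=0$. Its diagram
is the cycle of length four, so $W$ is right-angled and irreducible. The
measure $\mu$ is the free convolution $\vartheta\boxplus\vartheta$, where
\[
\vartheta=\tfrac14\delta_{-2}+\tfrac12\delta_0+\tfrac14\delta_2,\qquad
G_\vartheta(\omega)=\frac{\omega^2-2}{\omega(\omega^2-4)} .
\]
By the subordination theorem for free convolution (see \cite{Bel08}), there is
an analytic self-map $\omega$ of the upper half-plane with
\[
G_\mu(z)=G_\vartheta(\omega(z)),\qquad 2\omega(z)=z+1/G_\mu(z).
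\]
These equations give $z=\omega^3/(\omega^2-2)$. Since $\mu$ is symmetric,
$G_\mu(ix)$ is purely imaginary for $x>0$. So $\omega(ix)=i\eta$, where
$\eta>0$ and $x=\eta^3/(\eta^2+2)$. As $x\to0$, we have $\eta\to0$ and
\[
|\operatorname{Im}G_\mu(ix)|=\frac{\eta^2+2}{\eta(\eta^2+4)}\to\infty .
\]
A density bounded by $M$ would give $|\operatorname{Im}G_\mu|\le\pi M$. Hence
the density of $\mu$ is unbounded.

\subsection{Matrix coefficients}\label{matrix}

Let \eqref{operator} act on $\ell^2(W;\mathbb C^k)$, where the $c_s$ are
positive definite $k\times k$ matrices and $b_{w^{-1}}=b_w^*$. Define
$\|b\|_\ell$ using the operator norms of the matrices $b_w$. Note that the
on-site matrix $b_e$ does not contribute to $\|b\|_\ell$. Let $\psi(g)$ be the
$(g,e)$ block of $P$, and put $\mu(I)=\tr\psi(e)$, where $\tr$ is the
normalized trace. Let $\kappa$ be the largest number such that
$c(S)-2c(T)\ge\kappa$, as matrices, for every spherical set $T$. With these
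definitions, the first assertion of Theorem \ref{main}(i) remains true.

To see this, replace $\Tr_\alpha$ by $\Tr_\alpha\otimes\tr$. Since
$\sum_g\tr(\psi(g)^*\psi(g))=\mu(I)$, the proof of Lemma \ref{perturbation}
gives
\[
\|P(J_w\otimes b_w)P\|_{1,\alpha}\le2\ell_\alpha(w)\|b_w\|\,\mu(I).
\]
The support projection of $D_\alpha$ still has trace $2n_\alpha$, so Theorem
\ref{trace estimate} holds with the same proof. For $y=\sgn$, the computation
in Section \ref{balance proof} becomes
\begin{align*}
\sum_{\alpha\in\mathcal O}(\Tr_\alpha\otimes\tr)(Y_\alpha PD_\alpha P)
&=2\sum_{g\in W}\tr\Bigl(\bigl[c(S)-2c(\Des(g^{-1}))\bigr]
\psi(g)^*\psi(g)\Bigr)\\
&\ge2\kappa\,\mu(I).
\end{align*}
Comparing this with Theorem \ref{trace estimate}, we obtain
$(\kappa-\|b\|_\ell)\mu(I)\le n|I|/2$.

\end{document}
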